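# Euler numbers of Hitchin fibres, Severi strata and the Hecke trace

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fantechi, Göttsche and van Straten identified the Euler number of the compactified Jacobian of a rational curve with planar singularities with the multiplicity of the $\delta$-constant stratum. We extend their theorem to every semisimple group and refine it by the perverse filtration. The refined Euler number of the stable cohomology of an anisotropic Hitchin fibre is a product of local factors. The coefficients of each factor are the Euler obstructions of the Severi strata of a singularity, and the factor is a Hecke algebra trace of its braid.

## Introduction

Let $G$ be a complex semisimple group of rank $n$, with Cartan subalgebra $\mathfrak t\subset\mathfrak g$ and Weyl group $W$. Basic invariants of degrees $d_1,\dots,d_n$ give a map $\chi:\mathfrak g\to\mathfrak c=\mathbb C^n$. Let $\Delta$ be the discriminant on $\mathfrak c$. By a *singularity* we mean a germ $a:(\mathbb C,0)\to\mathfrak c$ with $\Delta(a)\not\equiv0$. It lifts to a Puiseux series $\gamma(x)$ with values in $\mathfrak t$ and monodromy $w\in W$. Put
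$$d=\operatorname{ord}\Delta(a),\qquad c=\operatorname{codim}\mathfrak t^w,\qquad \delta=(d-c)/2 .$$

Choose $\varphi\in\mathfrak g[[x]]$ with $\chi(\varphi)=a$. The affine Springer fibre
$$\mathrm{Gr}_a=\{g\in G((x))/G[[x]]\ :\ \mathrm{Ad}(g^{-1})\varphi\in\mathfrak g[[x]]\}$$
has dimension $\delta$. A lattice in the centraliser of $\varphi$ acts freely on it, with projective quotient [KL]. Let $e(a)$ be the Euler number of the *stable* cohomology of this quotient, that is, of the part on which the centraliser acts trivially.

Let $B$ be a small neighbourhood of the Taylor polynomial of $a$ among polynomial maps of degree $<2d$. We denote its centre again by $a$, and view its members $b$ as maps on a small disc. The zeros of $\Delta(b)$ are the *singular points* of $b$. Such a point is *simple* if it has $d=1$, and is a *node* if it has $d=2$ and $w=1$. We call $b$ *nodal* if it has no other singular points. The $\delta$-constant stratum $B^\delta$ is the locus where the $\delta$-invariants of the singular points add up to $\delta$. Let $m(a)$ be its multiplicity at $a$.

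**Theorem 1.** *For every semisimple group $G$ and every singularity $a$, one has $e(a)=m(a)$.*

For $G=SL_{n+1}$, take for $a$ the coefficients of a Weierstrass equation of a plane curve singularity. Then $B$ is a versal deformation. By [La], $e(a)$ is the Euler number of the compactified Jacobian of a rational curve with this one singularity. So this case is Theorem 1 of [FGS].

Theorem 1 is the value at $q=1$ of our main result, which involves three further objects. Put $z=q^{1/2}-q^{-1/2}$.

The *Severi stratum* $B_h\subset B$, for $0\le h\le\delta$, is the closure of the set of nodal maps with $\delta-h$ nodes. These maps have $c+2h$ simple points. We write $\mathrm{Eu}_{B_h}(a)$ for the local Euler obstruction, summed over the components.

The restriction of $a$ to a small circle is a conjugacy class $\beta_a$ in the braid group of $W$. Let $\pi$ be the full twist. The braid group maps to the Hecke algebra, which has basis $(T_u)_{u\in W}$ and quadratic relations $T_s^2=1+zT_s$. Let $\tau$ be the trace which takes the coefficient of $T_1$.

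Finally let $X$ be a smooth projective curve of genus $g$. Let $\mathcal L$ be the square of a line bundle, with $\deg\mathcal L>2g$. Let $A\subset\bigoplus H^0(\mathcal L^{d_i})$ be the *anisotropic* locus, where $\Delta(a)\not\equiv0$ and the monodromy of $a$ fixes no nonzero vector of $\mathfrak t$. Over $A$, the Hitchin fibration $F:M\to A$ of $\mathcal L$-valued $G$-Higgs bundles is proper, of relative dimension $N$ say. The stable cohomology $H^*(M_a)_{st}$ carries the perverse filtration, which we index from $0$ to $2N$. Put
$$E_a(q)=\sum_{i,j}(-1)^i\,q^{\,j-N}\dim\mathrm{Gr}^P_jH^i(M_a)_{st}.$$

**Theorem 2.** *Let $G$ be any semisimple group.*

*(1) For every singularity $a$ one has $B_0=B^\delta$, $\mathrm{Eu}_{B_0}(a)=m(a)$, and*
$$\sum_{h=0}^{\delta}\mathrm{Eu}_{B_h}(a)\,z^{c+2h}=\tau(\beta_a\pi).$$

*(2) Call this polynomial $\Phi(a)$. For every $a\in A$, with germs $a_p$ at its singular points,*
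$$E_a(q)=z^{\,n(2g-2)}\prod_p\Phi(a_p).$$

In type A these statements follow from earlier work. Shende [Sh] related the Severi strata to Hilbert schemes of points, and [MY], [MS1] related Hilbert schemes to the perverse filtration. With Kálmán's theorem [Ka], the identity in (1) then becomes the lowest order part of the Oblomkov–Shende conjecture [OS], which Maulik proved using stable pairs [Ma]. Weight polynomials in type A are computed in [KT]. Our proof uses none of these results. Nor does it use Theorem 2 of [FGS], which was corrected in [Z].

For other groups, homogeneous singularities were studied in [So] and [OY]. The idea that Hecke traces of $\beta_a$ should govern the perverse filtration for arbitrary $G$ is due to Trinh [T1], [T2]. Theorem 2 proves an identity of this kind with no condition on the singularity. It concerns Euler numbers, and we make no claim about individual Betti numbers.

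Here is the plan of the proof. We count $W$-covers of the line with $k$ branch points, together with an equivariant map to $\mathfrak t$ of prescribed behaviour at infinity. The count is a local Euler number $I_k$ (section B), and we evaluate it twice. In section C the covers give a Lagrangian cycle, which expresses $I_k$ by Euler obstructions. In section D a degeneration expresses $I_k$ by factorisations of $w$ into reflections. The Knizhnik–Zamolodchikov connection turns the second expression into the trace. Part (2) is reduced to nodal maps by characteristic cycles.

The last reduction combines the transversality argument of [FGS] with the microlocal viewpoint of [MS2]. Sections C and D borrow ideas from Gromov–Witten theory: degenerate contributions [Pa], reduction to generic curves [Par], and degeneration of the target [Li].

**Conventions.** We work over $\mathbb C$, and shrink representatives of germs freely. For a reflection $t$ we write $\alpha_t$ for one of its two roots. The coefficient of $w$ in an element $K$ of the group algebra is $[w]K$. We normalise $dd^c\log|x|$ to have mass one.

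**Preliminaries.** Let $\mathbb F,\mathbb E$ be complex vector bundles of total rank $k$ on a complex orbifold of dimension $k$. Let $\sigma$ be a section of $\mathbb F$, and let $\ell$ be a continuous section of $\mathbb E^\vee$ along $\{\sigma=0\}$ with compact zero set. We write $I(\sigma,\ell)$ for $(-1)^{\operatorname{rk}\mathbb E}$ times the local Euler number of $(\sigma,\ell)$. Equivalently, a hermitian metric turns $\ell$ into a section of $\mathbb E$, and $I(\sigma,\ell)$ is the local Euler number in $\mathbb F\oplus\mathbb E$. It is constant in families whose zeros stay in a compact set. Under proper generically finite pullback it is multiplied by the degree.

We use three facts about Euler obstructions on a manifold $S$.

(i) Every constructible function is uniquely a sum $\sum n_Z\mathrm{Eu}_Z$ over irreducible subvarieties. Its characteristic variety is the union of the conormal varieties $T^*_ZS$ with $n_Z\neq0$. Characteristic varieties are compatible with exterior products and non-characteristic pullback. For the stalkwise Euler number of a constructible complex, the characteristic variety lies in the singular support [KS, Ch. IX].

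(ii) Let $\rho$ be the squared distance from $a$ in some embedding of $S$. The graph of $\partial\rho$ meets $T_Z^*S$ over $a$ with local intersection number $(-1)^{\dim Z}\mathrm{Eu}_Z(a)$. This restates the definition in [Mac].

(iii) If $Z$ has only one limiting tangent space at $a$, then $\mathrm{Eu}_Z(a)$ is the multiplicity of $Z$ at $a$. This follows from the Segre class formula in [GS].

## A. The Severi strata

A *series of type $w$* is a series $\sum y_rx^r$ with $r\in\mathbb Q$, $y_r\in\mathfrak t$ and $wy_r=e^{2\pi ir}y_r$. Let $p$ be a singular point of a map $b$, with local lift $y$ and invariants $w_p,d_p,c_p,\delta_p$. In a coordinate centred at $p$, put
$$V_p=d\chi_y(\text{series of type }w_p\text{ with exponents }>-1).$$
These series are single-valued with exponents $>-1$, so $V_p\subset\mathcal O_p^n$. The determinant of $d\chi_y$ has order $d_p/2$. An eigenbasis of $w_p$ gives a basis of the source whose exponents add up to $-c_p/2$. Hence $V_p$ has colength $\delta_p$. It plays the role of the conductor.

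Consider a holomorphic family with smooth base $S$, either of maps on a disc without singular points near the boundary, or of sections of $\bigoplus\mathcal L^{d_i}$. Put $\delta(b)=\sum\delta_p$. Let $V_b$ be the kernel of
$$T_bS\longrightarrow\bigoplus_p\mathcal O_p^n/V_p .$$
We call the family *ample* if, for every $b$, this map is onto and $V_b$ maps onto each $V_p/\mathfrak m_pV_p$. We put
$$\Lambda=\{(b,\xi)\in T^*S:\ \xi|_{V_b}=0\}.$$
The next argument is modelled on the one for plane curves in [DH].

**Lemma A.1.** *Let $S$ be ample. Let $Z\subset S$ be a submanifold along which the multiplicities of the zeros of $\Delta(b)$ are constant. Then $T_bZ\subset V_b$, so $\operatorname{codim}Z\ge\delta(b)$. If equality holds, $b$ is nodal.*

*Near a nodal $b$, the maps with a non-simple singular point form a normal crossing divisor with one branch for each node. The intersection of the branches has tangent space $V_b$.*

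**Proof.** Along $Z$ a singular point $p$ moves holomorphically, and $y$ is holomorphic in $b$ and $(x-p)^{1/|W|}$. The orders of the $\alpha_t(y)$ are semicontinuous with constant sum, hence constant. So the variation of $y$ along a tangent vector of $Z$ has the form $-\dot p\,y'+\dot y$. Here $\dot y$ has exponents $\ge0$, and its constant term lies in the intersection $\mathfrak f$ of the walls through $y(p)$. This proves $T_bZ\subset V_b$.

It also shows that the image of $T_bZ$ in the $n$-dimensional space $V_p/\mathfrak m_pV_p$ lies in the image of $\mathbb Cy'+\mathfrak f$. If $T_bZ=V_b$, ampleness forces $\mathfrak f$ to be a single wall $\alpha=0$, with $\operatorname{ord}\alpha(y)\le1$. The order is then $1/2$ or $1$, so $p$ is simple or a node.

At a node, $\alpha^2$ is one of a system of local coordinates on $\mathfrak c$, and $\alpha(y)^2$ has a double zero. Its critical value is a function on $S$. The differential of this function is the map $T_bS\to\mathcal O_p^n/V_p\cong\mathbb C$. These differentials are independent by ampleness. ◇

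**Corollary A.2.** *Let $S$ be ample. An irreducible analytic subset of $T^*S$ contained in $\Lambda$ has dimension at most $\dim S$. In case of equality it is the conormal variety of the closure of a component of the locus of nodal maps with a given number of nodes. A constructible function with characteristic variety in $\Lambda$ is determined by its values at nodal maps.*

**Proof.** Stratify $S$ by submanifolds $Z$ as in A.1. Over $Z$ the fibres of $\Lambda$ have dimension $\delta(b)\le\operatorname{codim}Z$. This gives the first two claims. For the third, suppose $\sum n_Z\mathrm{Eu}_Z$ is nonzero, and take $Z$ maximal with $n_Z\ne0$. The general point of $Z$ is nodal, and the value there is $n_Z$. ◇

Let $S$ be a family with a member that has the singularity $a$ at $0$. Let $Q_b$ be the Weierstrass polynomial of $\Delta(b)$ near $0$. Let $\psi(b)\in B$ be the remainder of $b$ modulo $Q_b^2$.

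**Lemma A.3.** *Near $0$, the maps $b$ and $\psi(b)$ have the same singular points, with the same invariants, braids and modules $V_p$. Moreover $d\psi(\dot b)\equiv\dot b$ modulo each $V_p$. If $T_aS\to\mathcal O^n/x^{2d}$ is onto, then $\psi$ is a submersion and $S$ is ample as a family on a small disc.*

**Proof.** We have $\Delta(\psi(b))\equiv\Delta(b)$ modulo $Q_b^2$, and both have $d$ zeros near $0$. So the zeros and their orders agree. At $p$, Hensel's lemma gives a lift of $\psi(b)$ which differs from $y$ in order at least $3d_p/2$. The two braids therefore agree. The two matrices $d\chi$ differ by a right factor congruent to $1$ to order $d_p$, so $V_p$ is unchanged.

Differentiating the division gives $d\psi(\dot b)\equiv\dot b$ modulo $Q_b$, and $Q_b\mathcal O_p^n\subset V_p$. At $b=a$, the difference $d\psi(\dot b)-\dot b$ modulo $x^{2d}$ depends only on $\dot b$ modulo $x^d$. Thus $d\psi_a$ is truncation followed by a unipotent automorphism. Finally, surjectivity of $T_bS\to(\mathcal O/Q_b^2)^n$ is an open condition, and $Q_b^2\mathcal O_p^n\subset\mathfrak m_pV_p$. ◇

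For the proof of Theorem 2(1) we may therefore assume that $\gamma$ has finitely many terms. Rescale $x$ so that $0$ is the only singular point in $|x|\le1$. Let $L$ be the finite-dimensional space of series of type $w$ with exponents in $(-1,2d)$.

**Lemma A.4.** *Let $S$ be the set of maps $b$ on the unit disc, close to $a$ in the $\ell^1$-norm of Taylor coefficients, whose lift on the unit circle has the form*
$$y_b=\gamma+\eta+(\text{terms with exponents}\le-1),\qquad\eta\in L .$$
*Then $S$ is a manifold of dimension $\dim L+\delta$. It is ample, and $\psi:S\to B$ is a submersion.*

**Proof.** On the unit circle $d\chi_\gamma$ is invertible. By the inverse function theorem, $y_b$ depends holomorphically on $b$ in the Banach space of two-sided $\ell^1$-series of type $w$. Send $b$ to the part of $y_b$ with exponents $>-1$. The differential of this map at $a$ has the right inverse $d\chi_\gamma$, whose image has codimension $\delta$. So it is a submersion with fibres of dimension $\delta$, and $S$ is the preimage of $\gamma+L$.

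A complement of $T_aS$ is the image under $d\chi_\gamma$ of the series with exponents $\ge2d$. It consists of multiples of $x^{2d}$, so A.3 applies. ◇

## B. Admissible covers

Fix $w\in W$. Let $H_k$ be the stack of the following data.

- A nodal curve $C$ of genus $0$ with a map $x:C\to\mathbb P^1$. The map is an isomorphism on one *main component*. It contracts the remaining trees, the *bubbles*, to points of $\mathbb C$.
- Distinct smooth points $p_1,\dots,p_k\neq\infty$, the *branch points*. Each contracted component has at least three special points.
- An admissible $W$-cover $\Sigma\to C$, possibly disconnected. It is unramified outside the nodes, the $p_i$ and $\infty$. Its monodromy at each $p_i$ is a reflection.
- An identification of $\Sigma$ near $\infty$ with the standard cover on which the equivariant $\mathfrak t$-valued functions are the series of type $w$.

We need two variants. In $H_k^0$ there is one more marked point $o$, with $x(o)=0$ and arbitrary monodromy. In $H_k^+$ there are two more marked points $o,o'$, both unramified, with $x(o)=0$. On $H_k^+$ we put $\varepsilon=x(o')$. We write $x/\varepsilon$ for the degree one map $C\to\mathbb P^1$ sending $o,o',\infty$ to $0,1,\infty$, which is defined also when $\varepsilon=0$.

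By the theory of [ACV], these are smooth Deligne–Mumford stacks with normal crossing boundary. They have dimensions $k$, $k$, $k+1$, and are proper over the space of positions $x(p_i)$ (and $\varepsilon$).

Let $\mathcal N$ be the sheaf on $C$ of equivariant $\mathfrak t$-valued functions on $\Sigma$. Let $\Omega$ be the sheaf of equivariant sections of $\omega_\Sigma\otimes\mathfrak t$. In the three cases define $\mathcal N^-$ to be, respectively,
$$\mathcal N\otimes x^*\mathcal O(-[0]),\qquad\{\text{sections of }\mathcal N\text{ vanishing over }o\},\qquad\mathcal N\otimes(x/\varepsilon)^*\mathcal O(-[0]).$$
Put
$$\mathbb F=H^1(C,\mathcal N^-),\qquad\mathbb E=H^0(C,\Omega(\log\infty)).$$

**Lemma B.1.** *$\mathbb F$ and $\mathbb E$ are vector bundles of total rank $k$. On $H_k$ the rank of $\mathbb E$ is $(k-c)/2$. On $H_k^0$ the rational Chern classes of $\mathbb F\oplus\mathbb E$ vanish.*

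**Proof.** Regular functions on $\Sigma$ are locally constant. It follows that $H^0(\mathcal N^-)=0$, and by duality that $H^1(\Omega(\log\infty))=0$. On a smooth $C$, the sheaf $\mathcal N$ has rank $n$ and degree $-\frac12\sum\operatorname{codim}\mathfrak t^v$, where $v$ runs over the local monodromies. Riemann–Roch gives the ranks.

On $H_k^0$ we have $\mathbb F^\vee=H^0(\Omega(\log o))$. Taking residues, both $\mathbb F^\vee$ and $\mathbb E$ differ from the Hodge bundle $\mathbb E_0=H^0(\Omega)$ by flat bundles. As $\mathfrak t$ is self-dual, Mumford's relation for admissible covers [BGP] gives $c(\mathbb E_0)c(\mathbb E_0^\vee)=1$. ◇

Let $\Gamma$ be a finite series of type $w$ with positive exponents, on which no root vanishes identically. The main case is $\Gamma=x\gamma$. From now on the branch points are confined to a small disc in which $0$ is the only singular point of $\chi(\Gamma)$.

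Viewed as a principal part at $\infty$, the series $\Gamma$ defines a section $\sigma$ of $\mathbb F$. Let $\mathcal M$ be its zero locus. At a point of $\mathcal M$ there is a unique section $Y$ of $\mathcal N^-$ on $C\setminus\infty$ with expansion
$$Y=\Gamma+\sum_{r\le0}U_rx^r\quad\text{at }\infty .$$
On the main component $Y$ vanishes over $x=0$. In the case of $H_k$, the quotient $y=Y/x$ is a section of $\mathcal N$ on $C\setminus\infty$.

Let $\mathcal M_0\subset\mathcal M$ be the locus where all $x(p_i)$ vanish. It is compact, or proper over the $\varepsilon$-line in the case of $H_k^+$. On $\mathcal M_0$ all $U_r$ vanish. The converse holds too, because each $x(p_i)$ is a singular point of $\chi(Y)$. So finitely many $U_r$ cut out $\mathcal M_0$. Using a sufficiently large finite set of exponents $r\le 0$, put
$$\rho=\sum|U_r|^2,\qquad \ell(\omega)=\sum\langle\overline{U_r},\omega_r\rangle\quad\text{for }\ \omega=\sum\omega_rx^r\,\frac{dx}x .$$
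Thus $\ell$ is a section of $\mathbb E^\vee$ along $\mathcal M$.

**Lemma B.2.** *Take a holomorphic arc in $\mathcal M$ with parameter $s$. For small $s\neq0$, the form $\omega_s=s\,\partial_sY\,dx/x$ on the main component, extended by zero, lies in $\mathbb E$. For real $s$ one has $2\operatorname{Re}\ell(\omega_s)=s\,d\rho/ds$. Near $\mathcal M_0$, the section $\ell$ vanishes only on $\mathcal M_0$.*

**Proof.** For $s\ne0$ the ramification points of the main component move without colliding. So $\partial_sY$ has exponents $>-1$ at each of them. At $x=0$, which does not move and where $Y$ vanishes, it has positive exponents. This proves the first claim, and the second is immediate.

If the third failed, the curve selection lemma would give a real analytic arc of zeros of $\ell$ leaving $\mathcal M_0$. Along it $d\rho/ds>0$ for small $s>0$. Complexifying the arc contradicts the second claim. ◇

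We define $I_k(\Gamma)=I(\sigma,\ell)$, computed near $\mathcal M_0\subset H_k$. For a conjugacy class $O\subset W$, we define $I_k^O(\Gamma)$ in the same way on the part of $H_k^0$ where the monodromy at $o$ lies in $O$. The formulas below hold for every large set of exponents, so this choice does not matter.

## C. A Lagrangian cycle

**Proposition C.1.** *There is a series $\zeta(\hbar)=\hbar+\cdots$, independent of $W$ and $a$, such that*
$$\sum_kI_k(x\gamma)\frac{\hbar^k}{k!}=\sum_h\mathrm{Eu}_{B_h}(a)\,\zeta(\hbar)^{c+2h}.$$
*The conormal varieties of the $B_h$ are contained in $\Lambda$.*

**Proof.** By A.3 and A.4 we may work on $S$, with the strata $S_h=\psi^{-1}B_h$ of dimension $\dim L+h$.

*Step 1: the cycle.* Letting $\Gamma=x(\gamma+\eta)$ vary gives a section of $\mathbb F$ on $H_k\times L$. Let $\mathcal M_S$ be the open part of its zero locus where $y$ is close to $\gamma$ on the unit circle. The map
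$$\mathcal M_S\to S,\qquad b=\chi(y),$$
is proper, because the branch points lie over the singular points of $b$. Its fibre over $a$ is $\mathcal M_0$.

Let $\mathbb T$ be the bundle of sections $\omega$ of $\Omega$ with poles only at $\infty$, such that the part of $\omega/dx$ with exponents $>-1$ lies in $L$. It is an extension
$$0\to\mathbb E\to\mathbb T\to L\to0 .$$
The localised Euler class of $\mathbb F$ is a class $[\mathcal M_S]$ of dimension $\operatorname{rk}\mathbb T$.

We claim that $\omega\mapsto d\chi_y(\omega/dx)$, taken on the main component, defines a map $\mathbb T\to TS$ over $\mathcal M_S$. We must check that the result has no pole at a point $p$ where a bubble is attached. The function $y$ is locally constant over the bubble. Let $W'$ be the stabiliser of $y(p)$. The projection of $\omega$ to $\mathfrak t^{W'}$ descends to a form on a rational tree with at most one simple pole, so it has no residue. Hence the residue of $\omega$ at $p$ is orthogonal to $\mathfrak t^{W'}$, and $d\chi_{y(p)}$ kills it. The claim follows.

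The image of $\mathbb T$ contains $V_b$, since forms regular on the affine part of the main component extend by zero.

Let $\mathcal C\subset\mathcal M_S\times_ST^*S$ be the locus of covectors which kill $\mathbb T$. Apply the localised Euler class of $\mathbb T^\vee$ to the pullback of $[\mathcal M_S]$. This gives a class of dimension $\dim S$ on $\mathcal C$. The image of $\mathcal C$ in $T^*S$ is closed, analytic and contained in $\Lambda$. By A.2 our class pushes forward to
$$\sum_Z n_{k,Z}\,[T^*_ZS],$$
where $Z$ runs over the components of the $S_h$.

For $k=c+2h$, the image of $\mathcal C$ contains the conormal bundle of the nodal locus with $\delta-h$ nodes. It therefore contains the closure of this bundle. This proves the last assertion of the proposition.

*Step 2: its value at $a$.* The vector $\eta$ and finitely many $U_r$ embed $S$. Intersect our cycle with the graph of $\partial(|\eta|^2+\rho)$. By the projection formula and (ii),
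$$\sum_Z(-1)^{\dim Z}n_{k,Z}\mathrm{Eu}_Z(a)$$
is the Euler number on $[\mathcal M_S]$ of the section $\partial|\eta|^2+\ell$ of $\mathbb T^\vee$.

Choose a smooth splitting $\mathbb T=\mathbb E\oplus L$, and consider the homotopy
$$\bigl(\ell|_{\mathbb E},\ \partial|\eta|^2+t\,\ell|_L\bigr),\qquad0\le t\le1 .$$
For $t>0$ its zeros are those of $\partial|\eta|^2+t\ell$. The argument of B.2, with $\eta$ and $t$ allowed to vary along the arc, shows that near $\mathcal M_0$ they all lie in $\mathcal M_0$. For $t=0$ this follows from B.2 itself, and the Euler number is $(-1)^{\operatorname{rk}\mathbb T}I_k$. Hence
$$I_k(x\gamma)=\sum_Z(-1)^{\operatorname{rk}\mathbb T-\dim Z}\,n_{k,Z}\,\mathrm{Eu}_Z(a).\tag{1}$$

*Step 3: the coefficients.* Let $b$ be a general point of a component $Z$ of $S_h$, and $\xi$ a general conormal vector at $b$. At a point of $\mathcal M_S$ over $b$, bubbles occur only at singular points of $b$. They are induced from double covers, since $y$ lies on just one wall there.

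Suppose there is a bubble at a node of $b$. Its double cover is connected, so it carries an anti-invariant form with simple poles at the two attaching points. This extends to an element of $\mathbb T$ which smooths that node of $b$ and no other. As $\xi$ is general, such a point does not lie in $\mathcal C$.

So we need only consider the open part $\mathcal M_1\subset\mathcal M_S$ where all branch points are near simple points of $b$. As a set it fibres over $Z$. The fibre is a disjoint union of products $\prod\mathcal G_{k_i}$, one for each distribution of the $k$ labelled branch points among the $c+2h$ simple points, with all $k_i$ odd. Here $\mathcal G_1$ is a point. For $k_i\ge3$, $\mathcal G_{k_i}$ is the stack of admissible double covers of a bubble with $k_i$ branch points, ramified at the attaching point $P$.

We show that the zero scheme is reduced along $\mathcal M_1$. On the cover of the main component, $\alpha(y)$ is a local coordinate at the attaching point. A first order deformation which smoothed this node would therefore produce a function on the double cover of the bubble with a single simple pole, at $P$. The residue theorem excludes this, because the dualising sheaf of that cover has no base point at $P$. Indeed, by stability the component through $P$ either has positive genus or contains a pair of non-separating nodes.

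Thus a first order deformation deforms the bubbles and the main component separately. The deformation of the main component is determined by its image in $T_bS$, which lies in $V_b=T_bZ$. So $\mathcal M_1$ is smooth.

Let $\mathbb E_i$ be the Hodge bundle of $\mathcal G_{k_i}$, and $\nu_i$ the tangent line at $P$. On $\prod\mathcal G_{k_i}$, up to trivial bundles, the class of $\mathbb F$ is $\sum\mathbb E_i^\vee$ and that of the normal bundle of $\mathcal M_1$ is $\sum\nu_i$. The map $\mathbb T\to TS$ has image $TZ$ and kernel $\bigoplus\mathbb E_i$. The excess intersection formula now gives
$$n_{k,Z}=\sum_{\sum k_i=k}\frac{k!}{\prod k_i!}\prod_i e_{k_i},\qquad e_1=1,\qquad e_{k_i}=\int_{\mathcal G_{k_i}}\frac{c(\mathbb E_i^\vee)^2}{c(\nu_i)}\quad(k_i\ge3).$$
Since $\operatorname{rk}\mathbb T-\dim Z=\sum(k_i-1)/2$, formula (1) proves the proposition with
$$\zeta=\sum_{k\text{ odd}}(-1)^{(k-1)/2}e_k\,\hbar^k/k!.\qquad◇$$

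**Corollary C.2.** *$B_0=B^\delta$ and $\mathrm{Eu}_{B_0}(a)=m(a)$.*

**Proof.** The local monodromies of $b$ multiply to $w$, so $\sum c_p\ge c$ and $\delta(b)\le\delta$. For $b\in B_0$, the limiting conormal spaces have dimension $\delta$ and annihilate $V_b$. Hence $\delta(b)=\delta$, and $V_b$ is the only limiting tangent space. By (iii), it remains to show $B^\delta\subset B_0$.

Let $b\in S$ have $\delta(b)=\delta$. Write each $w_p$ as a product of $c_p$ reflections. These fix $\mathfrak t^{w_p}$, which contains $y(p)$. Attaching bubbles with these monodromies gives a point of $\mathcal M_S$ over $b$, with $k=c$.

For $k=c$ we have $\mathbb E=0$. By duality this says that the terms of $\eta$ with exponents in $(-1,0)$ map onto $\mathbb F$. So $\mathcal M_S$ is smooth over $H_c$, of dimension $\dim L$. Its dense part without bubbles maps to $S$ with finite fibres. The image has codimension $\delta$ and consists of maps with $\delta(b)=\delta$. By A.1 its general points are nodal. ◇

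## D. Factorisations into reflections

For $\Gamma$ as in section B, put
$$r(t)=\operatorname{ord}_0\alpha_t(\Gamma),\qquad J_\Gamma=\sum_tr(t)\,t\ \in\mathbb Q[W],$$
where $t$ runs over the reflections. The element $J_\Gamma$ commutes with $w$.

**Proposition D.1.** $\displaystyle I_k^O(\Gamma)=\sum_{v\in O}[w]\,vJ_\Gamma^k$.

**Proof.** For $k=0$ both sides are $1$ if $w\in O$ and $0$ otherwise. Assume $k\ge1$. Write $\Gamma=\sum\Gamma_jx^{r_j}$ with $0<r_1<r_2<\cdots$.

*Step 1: a size function.* Let $H^\circ\subset H_k^0$ be the locus without bubbles. For a cover in $H^\circ$, let $R_j\ge0$ be the least radius such that $\Gamma_1x^{r_1},\dots,\Gamma_jx^{r_j}$ continue from $\infty$ to sections of $\mathcal N$ on $|x|>R_j$. Put $R=\max_jR_j^{r_j}$.

Join $\infty$ to $p_i$ by a path on which $|x|$ decreases strictly, and let $t_i$ be the resulting monodromy. If $|p_i|>R_j$, then $t_i$ fixes $\Gamma_1,\dots,\Gamma_j$. If $R_j>0$, this fails for some $p_i$ with $|p_i|=R_j$. As all $|p_i|<1$, it follows that
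$$R=\max_i|p_i|^{r(t_i)}.\tag{2}$$
The paths deform with the cover, so (2) holds locally with constant exponents. Hence $\log R$ is plurisubharmonic on $H^\circ$, and $(dd^c\log R)^k=0$.

For small $\epsilon>0$, the measure $(dd^c\log\max(R,\epsilon))^k$ is locally $\prod r(t_i)$ times the Haar probability measure of the torus $|p_i|^{r(t_i)}=\epsilon$. Fix distinct arguments of the $p_i$ and use radial paths. The covers then correspond to factorisations of $w$ into an element of $O$ and $k$ reflections. For each factorisation exactly one choice of radii lies on the torus. Therefore
$$\int_{H^\circ}\bigl(dd^c\log\max(R,\epsilon)\bigr)^k=\sum_{v\in O}[w]\,vJ_\Gamma^k.\tag{3}$$

*Step 2: dividing $\sigma$ by its size.* We treat each component of $H_k^0$ separately. Choose a proper generically finite map from a manifold $\widetilde H$ onto it, such that the functions $x(p_i)^{r_j}$ are defined on $\widetilde H$ and are locally totally ordered by divisibility. Such a map is obtained from a finite cover by blowing up. Both $I_k^O$ and the integral (3) get multiplied by its degree.

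Work near a point of $\widetilde H$ where all $x(p_i)$ vanish. Let $C_0,C_1,\dots$ be the chain of components from the main component to $o$. The other components form side trees attached to this chain. For $i\ge1$ choose a branch point on $C_i$ or on one of its side trees, and let $\lambda_i$ be its $x$-coordinate, a function on $\widetilde H$. Put $\lambda_0=1$. Then $x_i=x/\lambda_i$ is a coordinate on $C_i$, and it is constant on each side tree.

For the nearby smooth covers, either $R_j=0$ throughout, or $R_j$ is comparable to $|\lambda_{i(j)}|$ for a fixed index $i(j)\ge1$. The index is non-increasing in $j$, and equals $1$ for the last $j$. Let $f$ be one of the $\lambda_{i(j)}^{r_j}$ which divides all the others. Then $R$ is comparable to $|f|$. So the local functions $f$ define a divisor $D$, whose support is the compact set where all $x(p_i)$ vanish.

Put $c_j=\lambda_{i(j)}^{r_j}/f$. At every point some $c_j$ is nonzero. If $c_j\ne0$ at a point of $D$, then
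$$i(j')>i(j)\qu\text{ for all }j'<j\text{ with }R_{j'}\neq0,\tag{4}$$
since otherwise $c_{j'}$ would be unbounded. In this case we call $C_{i(j)}$ *dominant*. By (4) it determines $j$.

The class $\sigma$ is the sum of the Čech cocycles $\Gamma_jx^{r_j}$ on a circle around $\infty$. Terms with $R_j=0$ are coboundaries. For the others we can shrink the circle to $|x_{i(j)}|=\kappa$, where $\kappa$ is a large constant. Thus $\sigma=f\sigma'$, where $\sigma'$ is the class of the cocycles $c_j\Gamma_jx_{i(j)}^{r_j}$ on these circles. The circles stay away from the nodes, so $\sigma'$ is holomorphic. Globally it is a section of $\mathbb F(-D)$.

Let $\mathcal M'$ be the zero set of $\sigma'$. At a point of $\mathcal M'$ there is a unique piecewise holomorphic section $u$ of $\mathcal N^-$ with these cocycles as jumps. It depends holomorphically on the point: its values are integrals of the jumps against differentials of the third kind, which can be chosen holomorphically. Outside $D$,
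$$Y=fu+\sum\Gamma_jx^{r_j},\tag{5}$$
where the $j$-th term is included outside the $j$-th circle, and everywhere if $R_j=0$.

*Step 3: a nowhere vanishing differential.* At a point of $\mathcal M'\cap D$, the section $u$ is locally constant over every non-dominant component. Define
$$\omega=\begin{cases}u\,d\log x_i-du/r_j&\text{on a dominant component }C_i,\ i=i(j),\\ u\,d\log x_i&\text{on the other }C_i,\\0&\text{on the side trees.}\end{cases}$$
The operator in the first line kills $\Gamma_jx_i^{r_j}$. So $\omega$ has no jumps and does not depend on the circles. Its residues match at the nodes because $u$ is continuous there. It has no pole at $o$ because $u$ vanishes there. Thus $\omega$ is a section of $\mathbb E(-D)$ along $\mathcal M'\cap D$.

This section is continuous. It suffices to check convergence on compact subsets of the smooth part of a limit curve. On a dominant component the same formula is used at all nearby points. On any other component $du$ tends to zero, so its bounded coefficient is irrelevant.

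It vanishes nowhere. Suppose $\omega=0$ on a dominant component $C_i$, with $i=i(j)$. Then $u$ is locally a constant times $x_i^{r_j}$. Outside the circle it is bounded, hence zero. So the inner part of $u$ continues $c_j\Gamma_jx_i^{r_j}$ over all of $C_i$ and its side trees, as a locally constant multiple of $x_i^{r_j}$. Such a continuation persists on the nearby smooth covers. By (4) the terms with $j'<j$ continue over this region too. This contradicts the definition of $i(j)$.

*Step 4: comparison with $\ell$.* Take a holomorphic arc in $\mathcal M'$ with centre in $D$, not contained in $D$. Let $\omega_s$ be as in B.2, and let $e>0$ be the order of $f$ along the arc. We claim that
$$\lim_{s\to0}\omega_s/f=e\,\omega.\tag{6}$$

Work near a general point of $C_i$ or of one of its side components. If $\lambda_i$ vanishes identically on the arc, this point stays in a bubble over $0$. Then $\omega_s$ vanishes there, and so does $u$ by (5). Otherwise (5) gives, on the total space over the arc,
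$$d\log s\wedge\omega_s=dY\wedge d\log x=d(fu)\wedge d\log(\lambda_ix_i).$$
Hence $\omega_s/f$ tends to $e\,u\,d\log x_i-(\operatorname{ord}\lambda_i)\,du$. On a dominant component $\operatorname{ord}\lambda_i=e/r_j$, and on the others $du=0$. This proves (6).

By Step 3 and approximation, there is a real analytic section $\mu$ of $\mathbb E(-D)^\vee$ near $D$ with $\operatorname{Re}\mu(\omega)>0$ on $\mathcal M'\cap D$. Outside $D$ we regard $\mu$ as a section of $\mathbb E^\vee$.

Near $D$, no convex combination of $\ell$ and $\mu$ vanishes on $\mathcal M'\setminus D$. Otherwise the curve selection lemma would give a real analytic arc of such zeros leaving $D$. For small $s>0$, both $\operatorname{Re}\ell(\omega_s)$ and $\operatorname{Re}\mu(\omega_s)$ are positive, by B.2 and (6). This is a contradiction. Therefore $I(\sigma,\ell)=I(\sigma,\mu)$, where the right side is computed on the boundary of a neighbourhood of $D$.

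*Step 5: conclusion.* A metric turns $(\sigma',\mu)$ into a section of $(\mathbb F\oplus\mathbb E)(-D)$ without zeros near $D$. So $\mathbb F\oplus\mathbb E$ splits topologically as $\mathcal O(D)\oplus\mathbb V$, and our section becomes the canonical section of $\mathcal O(D)$. By B.1,
$$I(\sigma,\ell)=\int_Dc_{k-1}(\mathbb V)=\int_D(-D)^{k-1}.$$

The locally bounded functions $\log\max(R,\epsilon)$ and $\log(R/|f|)$ extend plurisubharmonically from the preimage of $H^\circ$. They define metrics on $\mathcal O$ and on $\mathcal O(-D)$, which agree where $R>\epsilon$. By Stokes' theorem the difference of their Monge–Ampère masses is $\int_D(-D)^{k-1}$. Neither measure charges proper analytic subsets [BT]. So the second mass is zero by Step 1, and the first is given by (3). ◇

**Proposition D.2.** *There is a central element $K\in\mathbb Q[W][[\hbar]]$, depending only on $W$, such that for all $w$ and $\Gamma$*
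$$\sum_kI_k(\Gamma)\frac{\hbar^k}{k!}=[w]\,K\exp(\hbar J_\Gamma).$$

**Proof.** By B.2, the number $I(\sigma,\ell)$ is the same on all fibres of $\varepsilon:H_k^+\to\mathbb C$ near $\varepsilon=0$, if components are counted with multiplicity. For $\varepsilon\neq0$ the fibre maps properly and birationally to $H_k$, and all data are pulled back. So the number is $I_k(\Gamma)$.

The fibre $\varepsilon=0$ is a union of boundary divisors. On each, a node separates an *inner* curve from an *outer* curve. The inner curve carries $o$, $o'$ and a chosen set of $k'$ branch points. The outer curve contains the main component. Fix the class $O$ of the monodromy at this node. The multiplicity of the divisor is the order of the elements of $O$.

Taking the node as marked point, the outer curve defines a smooth proper map from the divisor to $H^0_{k-k'}$. The fibre has dimension $k'$. It parametrises inner covers with a gluing at the node, and depends only on $O$ and $k'$. Restriction to the inner curve gives exact sequences
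$$0\to\mathbb F_{\rm out}\to\mathbb F\to\mathbb F_{\rm in}\to0,\qquad0\to\mathbb E_{\rm out}\to\mathbb E\to\mathbb E_{\rm in}\to0 .$$
The left terms are the bundles of $H^0_{k-k'}$. The right terms are $H^1(\mathcal N^-)$ and $H^0(\Omega(\log\text{node}))$ of the inner curve.

The section $\sigma$ is the section $\sigma_{\rm out}$ of $\mathbb F_{\rm out}$, and $\ell$ restricts to $\ell_{\rm out}$. Hence the divisor contributes $K_{O,k'}\,I^O_{k-k'}(\Gamma)$. Here $K_{O,k'}$ is the multiplicity times the Euler number of $\mathbb F_{\rm in}\oplus\mathbb E_{\rm in}$ on the fibre, so it is independent of $w$ and $\Gamma$. Thus
$$I_k=\sum_{O,k'}\binom k{k'}K_{O,k'}\,I^O_{k-k'} .$$
Now apply D.1, with $K=\sum_{O,k'}K_{O,k'}\frac{\hbar^{k'}}{k'!}\sum_{v\in O}v$. ◇

## E. Proof of Theorem 2

**Proof of (1).** Put $q=e^\hbar$. The Knizhnik–Zamolodchikov connection
$$d-\frac\hbar{2\pi i}\sum_tt\,d\log\alpha_t$$
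on the regular part of $\mathfrak t$ is flat and $W$-equivariant. Its monodromy identifies the Hecke algebra over $\mathbb C[[\hbar]]$ with $\mathbb C[W][[\hbar]]$ (see [BMR]).

Pulled back along $\Gamma$, the connection has a simple pole at $x=0$ with residue $-\hbar J_\Gamma/2\pi i$. The gauge transformation to constant coefficients which is $1$ at $x=0$ exists and is unique order by order in $\hbar$. It is therefore equivariant under $w$. So the braid $\beta_\Gamma$ of $\chi(\Gamma)$ maps to a conjugate of $w^{-1}\exp(\hbar J_\Gamma)$.

Every trace on the group algebra has the form $u\mapsto[1]K'u$ with $K'$ central. Hence there is a central $K'$ such that, for all $w$ and $\Gamma$,
$$\tau(\beta_\Gamma)=[w]\,K'\exp(\hbar J_\Gamma).$$

We show $K=K'$ by testing one series for each $w$. Take $\Gamma=\sum_{0<r\le1}\Gamma_rx^r$, with $\Gamma_r$ general in the $e^{2\pi ir}$-eigenspace of $w$. The eigenspaces span $\mathfrak t$, so $0<r(t)\le1$ for all $t$.

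A point of $\mathcal M_0\subset H_k$ has $y=\Gamma/x$ on the main component. If $w\ne1$ this series has a pole, so all $I_k$ vanish. If $w=1$ it is a constant regular vector, so there can be no branch points. Thus the series in D.2 is $0$ for $w\ne1$ and $1$ for $w=1$.

On a small circle, the argument of $\alpha_t(\Gamma)$ increases with speed close to $r(t)\le1$. Cut the circle into two halves at a general angle. On each half, $\operatorname{Re}\Gamma$ crosses every wall at most once, and each crossing contributes a positive generator of the braid group. So $\beta_\Gamma=T_uT_{u'}$, with $uu'$ conjugate to $w$. The trace $\tau(T_uT_{u'})$ is $1$ if $uu'=1$ and $0$ otherwise.

Hence $[w](K-K')\exp(\hbar J_\Gamma)=0$ for all these test series. Looking at the lowest order in $\hbar$ gives $K=K'$.

Now take $\Gamma=x\gamma$, whose braid is $\beta_a\pi$. By C.1 and D.2,
$$\sum_h\mathrm{Eu}_{B_h}(a)\,\zeta^{c+2h}=\tau(\beta_a\pi).$$
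For a simple point and $W$ of order two, this reads $\zeta=\tau(T_s^3)=z$. Together with C.2, this proves (1). ◇

For (2) we use the following results of Ngô [N, §§4, 6, 7]. They are stated there in large characteristic, and hold over $\mathbb C$ with the same proofs.

- The stack $M$ is smooth and Deligne–Mumford, and $F$ is proper. One has $2N=n(2g-2)+\sum d_p$.
- If all singular points of $b$ are simple, then $H^*(M_b)_{st}$ is the exterior algebra on $\mathbb H_b=H^1(\Sigma_b,\mathfrak t)^W$. Here $\Sigma_b$ is the cameral curve, the $W$-cover of $X$ on which $b$ lifts to $\mathfrak t\otimes\mathcal L$.
- If for each $i$ the locus $\delta(b)\ge i$ has codimension at least $i$, then the stable parts of the perverse cohomology sheaves of $RF_*\mathbb C$ are the intersection complexes of the local systems $\bigwedge^j\mathbb H$.

**Lemma E.1.** *The family $A$ is ample. At every point of $M_b$, the image of $dF$ contains $V_b$.*

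**Proof.** The $V_p$ define a subsheaf $\mathcal V\subset\bigoplus\mathcal L^{d_i}$ with $H^0(\mathcal V)=V_b$. It is isomorphic to $\mathcal N^\vee\otimes\mathcal L$, where $\mathcal N$ is formed on the normalised cameral curve. So $H^1(\mathcal V(-p))$ is dual to $H^0(\mathcal N\otimes\omega_X\otimes\mathcal L^{-1}(p))$. This vanishes because the line bundle has negative degree. Ampleness follows.

At a Higgs bundle $(\mathcal E,\varphi)$, the tangent space of $M$ is the first hypercohomology of $\operatorname{ad}\varphi:\operatorname{ad}\mathcal E\to\operatorname{ad}\mathcal E\otimes\mathcal L$. It maps onto the sections of the cokernel. The map $dF$ is induced by $d\chi_\varphi$ on this cokernel, where it has torsion kernel. So the image of $dF$ is $H^0(\operatorname{im}d\chi_\varphi)$.

It remains to see that $\operatorname{im}d\chi_\varphi\supset\mathcal V$. Locally $d\chi_\varphi$ factors through the orthogonal projection to the centraliser $\mathfrak t_\varphi\subset\mathfrak g((x))$, which we identify with the series of type $w_p$. The projection of $\mathfrak g[[x]]$ is the lattice dual to $\mathfrak t_\varphi\cap\mathfrak g[[x]]$. Elements of this intersection have integral eigenvalues, hence exponents $\ge0$. So the dual lattice contains all series with exponents $>-1$. ◇

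**Proof of (2).** By E.1 and the estimate for proper direct images [KS, 5.4.4], the singular support of $RF_*\mathbb C$ lies in $\Lambda$. The same then holds for the summands of its perverse cohomology. So the function $b\mapsto E_b(q)$ has characteristic variety in $\Lambda$.

Near $a$, Lemma A.3 gives maps $\psi_p$ to the bases $B(a_p)$. Define a second function
$$E'_b=z^{\,n(2g-2)}\prod_p\sum_h\mathrm{Eu}_{B_h(a_p)}(\psi_p(b))\,z^{c_p+2h}.$$
By C.1, A.3 and ampleness, the map $(\psi_p)$ is non-characteristic, and $E'$ also has characteristic variety in $\Lambda$. We must show $E_a=E'_a$. By A.2 it suffices to compare the two functions at a nodal $b$, say with $i$ nodes.

Near $\psi_p(b)$ the Severi strata are unions of coordinate subspaces, by A.1. Hence
$$E'_b=z^{2N-2i}(1+z^2)^i .$$

By A.1 the codimension hypothesis of Ngô's support theorem holds, and near $b$ the local system $\mathbb H$ is singular along a normal crossing divisor. By the Picard–Lefschetz formula, the monodromy around each branch is a transvection in an equivariant vanishing cycle. These $i$ cycles are orthogonal. A relation among them would come from a nonzero equivariant $\mathfrak t$-valued function on the set of irreducible components of $\Sigma_b$. There is none, as $b$ is anisotropic.

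So locally $\mathbb H=\mathbb H_0\oplus\mathbb H_1\oplus\dots\oplus\mathbb H_i$. Here $\mathbb H_0$ is constant of rank $2N-2i$. Each other summand has rank two, with nontrivial unipotent monodromy around its own branch only. The stalk of the intersection complex of $\bigwedge^*\mathbb H$ is the tensor product of $\bigwedge^*\mathbb H_0$ with the invariants of the other exterior algebras. Therefore
$$E_b(q)=q^{-N}(1-q)^{2N-2i}(1-q+q^2)^i=z^{2N-2i}(1+z^2)^i .\qquad◇$$

## F. Proof of Theorem 1

We place the singularity on the analogue of a rational curve. Write $w=t_1\cdots t_c$ as a product of reflections. Choose reflections $s_1,\dots,s_{n-c}$ whose roots complete those of the $t_i$ to a basis. Take a $W$-cover of $X=\mathbb P^1$ with local monodromies
$$w,\ t_c,\dots,t_1,\ s_1,s_1,\dots,s_{n-c},s_{n-c},$$
the first one at $0$.

For $\deg\mathcal L$ large, $\mathcal N\otimes\mathcal L$ has a section which agrees with $\gamma$ to high order at $0$ and has simple points at the other branch points. Its image under $\chi$ is a point $a'\in A$. The remaining singular points of $a'$ have trivial monodromy, so $\sum c_p=2n$ and $\sum\delta_p=N$. The fibre $\mathrm{Gr}_a$ with its symmetries depends only on a finite jet of $a$ [N, §3.5]. So we may replace $a$ by the germ of $a'$ at $0$.

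Putting $q=1$ in Theorem 2 gives
$$e\bigl(H^*(M_{a'})_{st}\bigr)=\prod_pm(a'_p).\tag{7}$$

Let $\mathcal P$ be the Picard stack acting on $M_{a'}$, and $\mathcal P_p$ the quotient of the centraliser which acts on $\mathrm{Gr}_{a'_p}$, as in [N, §§3.3, 4.3]. They have dimensions $N$ and $\delta_p$. Let $p$ run over the singular points and one further point. Put $\mathcal Q=\prod\mathcal P_p$ and $\mathrm{Gr}=\prod\mathrm{Gr}_{a'_p}$. The product formula [N, §4.15] says that $M_{a'}$ is homeomorphic to $(\mathrm{Gr}\times\mathcal P)/\mathcal Q$.

The map $\mathcal Q\to\mathcal P$ is onto on components, thanks to the further point [N, §4.10]. Its kernel $\Pi$ is a quotient of the group of sections of an anisotropic torus over an affine curve, so it is finitely generated. By the dimension count the map is onto. Hence the coarse space of $M_{a'}$ is homeomorphic to $\Pi\backslash\mathrm{Gr}$.

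The map $\Pi\to\pi_0(\mathcal Q)$ has finite kernel and cokernel. By the Cartan–Leray spectral sequence, the left side of (7) equals
$$\sum_{i,j}(-1)^{i+j}\dim H_i\bigl(\pi_0(\mathcal Q),H_j(\mathrm{Gr},\mathbb Q)\bigr).$$
The same formula for a single point computes $e(a'_p)$, whichever lattice is used. So the Künneth formula gives
$$\prod_p e(a'_p)=\prod_p m(a'_p).$$

All factors with $p\neq0$ are equal to $1$. At a simple point, $\mathrm{Gr}_{a_p'}$ is a single discrete orbit, and $B^\delta=B$. At a point with trivial monodromy, the centraliser contains a maximal torus of $G$. Its fixed points form one free orbit of the cocharacter lattice, so $e=1$. Theorem 2(1) at $z=0$ gives $m=1$, since the braid is pure. Hence $e(a)=m(a)$. ◇

## G. Examples

**Example 1.** Let $G=SL_2$ and consider $y^2=x^k$. Then $\beta_a\pi=T_s^{k+2}$, and the quadratic relation gives
$$\Phi(a)=\sum_i\binom{k-i}{i}z^{k-2i}.$$
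So the closure of the $i$-nodal locus has Euler obstruction $\binom{k-i}i$. For $k=2\delta+1$ we recover $e=m=\delta+1$.

**Example 2.** Let $G$ have type $G_2$, and let $\gamma$ be $x^{1/2}$ times a regular vector. Then $w=-1$, $c=\delta=2$, and $\beta_a\pi=T_{w_0}^3$. The element $T_{w_0}$ acts by $q^{\pm3}$ on the index and sign representations, and by $\pm1$ on the other irreducible ones. In $\tau$ the first two characters have weights $1/P(q^{\pm1})$, where $P(q)=(1+q)(1+q+\dots+q^5)$. Since $\tau(T_{w_0})=0$,
$$\Phi(a)=\tau(T_{w_0}^3-T_{w_0})=\frac{q^9-q^3}{P(q)}+\frac{q^{-9}-q^{-3}}{P(q^{-1})}=3z^2+4z^4+z^6 .$$
Thus $e(a)=m(a)=3$, and the hypersurface $B_1$ has Euler obstruction $4$.

**Example 3.** Theorem 2 gives an algorithm for any singularity. List the walls crossed by $\operatorname{Re}(x\gamma)$ along a small circle, perturbed so that they are crossed one at a time. This gives a positive word $s_1\cdots s_l$ for $\beta_a\pi$.

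Consider the sequences $1=u_0,u_1,\dots,u_l=1$ in $W$ in which each step is of one of two kinds:

- a move, $u_i=u_{i-1}s_i$;
- a pause, $u_i=u_{i-1}$, allowed only when $u_{i-1}s_i$ is shorter than $u_{i-1}$.

By the multiplication rule of the Hecke algebra, $\mathrm{Eu}_{B_h}(a)$ is the number of such sequences with $c+2h$ pauses. In particular all these Euler obstructions are non-negative. For powers of a Coxeter element, counts of this kind are studied in [GLTW].
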